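\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\sF}{\mathscr F}
\newcommand{\fT}{\mathfrak T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\ex}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spine}{spine}
\DeclareMathOperator{\dist}{dist}

\title[Generic regularity in dimension 12]{Generic regularity for minimizing hypersurfaces in dimension 12, modulo unknown cones}
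\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, after a $C^\infty$-small perturbation of the Plateau boundary or of the metric, an area-minimizing hypersurface in ambient dimension $12$ has no singular point whose tangent cones are all cylinders over quadratic hypercones. Generic regularity therefore holds in dimension $12$ unless $\R^9$ contains a minimizing hypercone other than the known ones. In ambient dimension $n+1\ge13$, such points generically form a set of dimension at most $n-11.1$. We also treat cylinders over regular, strictly stable, strictly minimizing hypercones, with no integrability assumption.
\end{abstract}

\maketitle

\section{Introduction}

An area-minimizing hypersurface in an $(n+1)$-dimensional manifold is smooth outside a set of Hausdorff dimension at most $n-7$. One expects that, in every dimension, a small perturbation of the boundary or of the metric removes this set. This was proved for $n+1=8$ by Hardt--Simon \cite{HS} and Smale \cite{Sm}, and for $n+1=9,10$ by Chodosh--Mantoulidis--Schulze \cite{CMS1}. Chodosh--Mantoulidis--Schulze--Wang \cite{CMSW} reached $n+1=11$. For $n+1\ge12$ they obtained the generic dimension bound $n-10-\epsilon_n$, improving on \cite{CMS2}.

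Two things stand in the way of dimension $12$. The first is that minimizing hypercones in $\R^8$ and $\R^9$ have not been classified; see \cite[Remark 1.8]{CMSW}. The second is that the existing estimates fall short even for the known cones. If every singular cone were a cylinder over a quadratic one, the bound in \cite[Theorem 1.4]{CMSW} would still exceed $n-10.41$. This paper removes the second obstacle and a part of the first.

\subsection{Overview of the new ideas}
The perturbation sweeps out a one-parameter family of disjoint minimizers. Near a cone $C\times\R^k$, the singular points of the whole family lie close to the spine $\R^k$. Two such points at distance $\rho$ have parameters differing by roughly $\rho^{1+\alpha}$ at most, where $\alpha$ is the decay rate of the first Jacobi field of $C$. A Sard-type argument then bounds the singular set of a typical leaf by the dimension $k-1-\alpha$. For the Simons cone in $\R^{12}$ we have $k=4$ and $\alpha=2$, so we must gain strictly more than $1$.

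In \cite{CMSW} a minimizer is measured by its distance to the cone. That distance can be dominated by terms that are constant along the spine, and these hide finer information. We instead measure the failure of the minimizer to be invariant along a subspace $V$, by comparing it with \emph{the cylinder over its own slice}. At each scale, either this quantity decays, which improves the exponent $1+\alpha$, or the singular points lie near a hypersurface of $V$.

Taking $V$ to be the spine gains $1$. For the two quadratic cones in $\R^8$ this is borderline, and we go further in two ways. Where the minimizer approaches the cone quickly, we allow $V$ to bend and twist. Where it approaches slowly, we take $V$ to be a hyperplane in the spine. The slice then contains small necks, and our main estimate has to hold through them.

\subsection{The main theorems}
The quadratic hypercones are the rotations of
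\[
C_{a,b}=\{(x',x'')\in\R^{a+1}\times\R^{b+1}: b|x'|^2=a|x''|^2\}.
\]
Call a nonflat minimizing hypercone \emph{strict} if it is smooth away from the origin, strictly stable, and strictly minimizing in the sense of \cite{HS}. Minimizing quadratic hypercones are strict \cite[Appendix A]{CMSW}.

\begin{Def}
Let $p$ be a singular point of a minimizing hypersurface $\Sigma^n$. Consider those tangent cones at $p$, if any, whose spine has dimension at least $n-8$. We call $p$ \emph{standard} if they are all congruent to one cone $C\times\R^k$ with $C$ strict. We call $p$ \emph{quadratic} if each is a cylinder over a quadratic hypercone. The set of standard points is denoted by $\sing_{\rm st}\Sigma$.
\end{Def}

The remaining tangent cones are unrestricted. Quadratic points are standard, because the possible cross-sections $C_{3,3}$, $C_{2,4}$, $C_{3,4}$, $C_{2,5}$, $C_{1,6}$ have distinct densities (to three decimals: $1.473$, $1.481$, $1.466$, $1.478$, $1.523$).

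\begin{Thm}\label{thm:plateau}
Let $n+1\ge12$, and let $\Gamma^{n-1}\subset\R^{n+1}$ be a smooth, closed, oriented submanifold. Then $\Gamma$ has arbitrarily $C^\infty$-small perturbations $\Gamma'$ with the following property. Each minimizing integral current bounded by $\Gamma'$ is a multiplicity-one hypersurface $\Sigma$ with $\dim\sing\Sigma\le n-10-\epsilon_n$, as in \cite{CMSW}, and in addition
\begin{equation}\label{eq:main}
\sing_{\rm st}\Sigma=\emptyset\ \text{ if } n+1=12,\qquad
\dim\sing_{\rm st}\Sigma\le n-11-\epsilon_*\ \text{ if } n+1\ge13 .
\end{equation}
Here $\epsilon_*>0$ is an absolute constant. For the set of quadratic points one may take $\epsilon_*=1/10$.
\end{Thm}

\begin{Thm}\label{thm:homology}
Let $(N^{n+1},g)$ be closed and oriented, with $n+1\ge12$, and fix a nonzero class in $H_n(N;\mathbb Z)$. Then $g$ has arbitrarily $C^\infty$-small perturbations for which each minimizer in the class is an integer combination of disjoint hypersurfaces, all satisfying the regularity conclusions of Theorem \ref{thm:plateau}.
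\end{Thm}

To my knowledge, the only known singular minimizing hypercones in $\R^9$ are the quadratic ones and the products of quadratic ones with a line.

\begin{Cor}\label{cor:class}
If there are no others, then in both problems minimizers are generically smooth in ambient dimension $12$, and generically satisfy $\dim\sing\Sigma\le n-11.1$ in higher dimensions.
\end{Cor}

\begin{Rem}
Theorems \ref{thm:plateau} and \ref{thm:homology} are unconditional, but they fall short of full generic regularity in dimension $12$. At nonstandard points, of which no example is known, I do not improve on \cite{CMSW}. The proof uses strictness in Lemma \ref{lem:liouville}, and it uses congruence of the tangent cones to have a fixed spectral gap. Dimension $13$ is not reached even for quadratic cones. There one meets the cubic $y_1^2y_2$, whose double zeros produce necks not covered by Lemma \ref{lem:neck}.
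\end{Rem}

\subsection{The technical ingredient}
Both theorems follow from a statement about families.

\begin{Thm}\label{thm:family}
Let $\sF$ be a family of minimizing boundaries with pairwise disjoint supports in a Riemannian manifold of dimension $n+1\ge12$. Let $\fT$ be a Lipschitz function on the union of the supports that is constant on each. Then for almost every $t$, the set of standard singular points in $\fT^{-1}(t)$ is empty if $n+1=12$, and otherwise has dimension at most $n-11-\epsilon_*$. For quadratic points one may take $\epsilon_*=1/10$.
\end{Thm}

\subsection{Strategy of proof and earlier work}
Section \ref{sec:nc} proves a non-concentration estimate relative to a slice. Section \ref{sec:point} uses it to linearize two leaves at once near a standard point. Section \ref{sec:step} derives the dichotomy described above, and Section \ref{sec:proof} sums it over scales.

The closest work is \cite{CMSW}. From it we take the families $\sF$, the separation estimate, the distinction between fast and slow decay, and the idea of confining singular points by means of a Jacobi field. Non-concentration estimates and the linear theory on cylinders are due to Simon \cite{Si94,Si21}. Sz\'ekelyhidi \cite{Sz} proved sup-norm estimates relative to comparison surfaces with necks, by constructing barriers. Our estimate is in that spirit, but it is proved by blow-up and needs no constructed comparison surface. Sliding Hardt--Simon leaves, as in Lemma \ref{lem:liouville}, is also central in \cite{ES}. The covering argument adapts \cite{FROS,CMSW} and the sorting of scales in \cite{CN}. The preprint \cite{Ch} announces a stronger statement for $C^3$-generic metrics. Its perturbation theorem concerns isolated singular points, and the non-isolated case is only outlined there; we do not use it.

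\section{Preliminaries and notation}

A \emph{minimizer} is a minimizing boundary, identified with its support. Convergence of minimizers is local Hausdorff convergence, and it is smooth near regular points of the limit. Minimizers in $\R^{n+1}$ have connected regular part \cite{BG}, so two that share an open piece coincide. We pass to subsequences without comment. The letters $K,c$ denote positive constants that may change, and $a\approx b$ means $ca\le b\le Ka$.

The regularity scale $r_\Sigma(X)$ is the supremum of those $s$ for which $\Sigma\cap B_s(X)$ is smooth with curvature at most $1/s$. It is continuous under convergence \cite[Lemma 2.4]{CMS1}. Hence so is
\[
\varrho_\Sigma(X)=\inf_{Z\in\Sigma}\big(|X-Z|+r_\Sigma(Z)\big),
\]
a function on the ambient space which vanishes exactly on $\sing\Sigma$.

\subsection{Jacobi fields on cylinders}
Fix a strict cone $C\subset\R^{m+1}$ and let $\cC=C\times\R^k$, with $m+k=n$ and $k\ge1$. Write points as $(x,y)$ and put $r=|x|$. Let $r^{\gamma_i}\psi_i$, with $-\frac{m-2}2<\gamma_1<\gamma_2\le\cdots$, be the homogeneous Jacobi fields on $C$ given by the eigenfunctions $\psi_i$ of the link. Put $\alpha=-\gamma_1$ and $\phi=r^{-\alpha}\psi_1>0$. By results of J.~Zhu and Z.~Wang, recalled in \cite[Lemmas 5.3, 5.4]{CMSW},
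\[
\alpha\ge\alpha_m:=\tfrac{m-2}2-\sqrt{\tfrac{(m-2)^2}4-(m-1)}>1,
\]
and there is an absolute $\Delta>0$ such that $\alpha\ge2+\Delta$ if $m=7$ and $C$ is not quadratic. Note that $\alpha_7=2$ and $\alpha_8>\alpha_9>1.4$. We set $\epsilon_*=\min\{1/10,\Delta\}$.

Fix $\beta\in(\alpha,\frac{m-2}2)$. A Jacobi field $v$ on $\cC$ is \emph{admissible} if $r^\beta v$ is locally bounded. By interior estimates, $|\nabla v|^2+r^{-2}v^2$ is then locally integrable. So the following results of \cite{Si21,ES} apply; see \cite[Propositions 3.16, 3.19 and Lemma 3.21]{CMSW}.

\begin{enumerate}[(J1)]
\item The space $\cJ_d$ of admissible fields homogeneous of degree $d$ is finite dimensional. It is spanned by fields $r^{\gamma_i}\psi_i\,q(r^2,y)$, where the polynomial $q$ is determined by $q(0,y)$, an arbitrary form of degree $d-\gamma_i$. It is trivial unless $d$ lies in the discrete set $\cD=\{\gamma_i+l: i\ge1,\ l\in\mathbb Z_{\ge0}\}$. On balls about $0$, an admissible field is the $L^2$-orthogonal sum of its homogeneous parts. In particular, if $\sup_{B_R}r^\beta|v|=O(R^{\beta+d})$ as $R\to\infty$, only degrees $\le d$ occur. If this holds as $R\to0$, only degrees $\ge d$ occur.
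\item A nonnegative admissible field on all of $\cC$ is a multiple of $\phi$.
\end{enumerate}

Let ${\rm Trl}\subset\cJ_0$ and ${\rm Rot}\subset\cJ_1$ be the fields induced by translations and rotations.

Suppose $C$ is $C_{3,3}$ or $C_{2,4}$. Then $\alpha=2$, and we take $\psi_1=1$. The Laplace eigenvalues $\mu_i$ of the link begin with $0,6,12,16$ and $0,6,12,15$ respectively, and $\gamma_i=\frac12(\sqrt{1+4\mu_i}-5)$. Fields on $C$ of degree $0$ and $1$ are translations and rotations \cite{SS}. For a polynomial $P(y)$, let $[P]=r^{-2}q(r^2,y)$ be the admissible field with $q(0,y)=P$. The map $P\mapsto[P]$ commutes with translations in $y$. We obtain:

\begin{enumerate}[(J3)]
\item For these two cones, $\cD\cap(-\infty,\frac75]=\{-2,-1,0,1\}$ and $\frac95,\frac{12}5\notin\cD$. Moreover
\[
\cJ_0={\rm Trl}\oplus\{[P]:P\text{ a quadratic form}\},\qquad
\cJ_1={\rm Rot}\oplus\{[P]:P\text{ a cubic form}\}.
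\]
\end{enumerate}

\subsection{The Hardt--Simon foliation}
By \cite{HS} (see \cite[Appendix H.2]{CMSW}), there is a function $\Lambda(x)$, homogeneous of degree $1+\alpha$ and $C^1$ away from $0$, whose level sets $T_\lambda=\{\Lambda=\lambda\}\times\R^k$ are minimizers. Here $T_0=\cC$, and $T_\lambda$ is smooth for $\lambda\neq0$. We have $|\nabla\Lambda|\approx r^\alpha$. The function $1/|\nabla\Lambda|$ is a Jacobi field on each leaf, and it equals $\phi$ on $\cC$. Note that $\varrho_{T_\lambda}\approx r+|\lambda|^{1/(1+\alpha)}$.

\begin{Lem}\label{lem:liouville}
\begin{enumerate}[(i)]
\item A Jacobi field $v$ on $T_\lambda$ with $|v|\le Kr^{-\beta}$ vanishes.
\item A nonempty minimizer $T\subset\R^{n+1}$ with $\dist(\cdot,T_\lambda)\le Kr^{-\beta}$ on $T\cap\{r\ge K\}$ equals $T_\lambda$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) For $\lambda=0$ use (J1) and $\beta>\alpha$. For $\lambda\ne0$, the quotient $v|\nabla\Lambda|$ is bounded and tends to $0$ uniformly as $r\to\infty$. If $v\ne0$, a limit of its translates in $y$ has a nonzero extremum. This contradicts the strong maximum principle.

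(ii) On $T$, the function $\Lambda$ is bounded and tends to $\lambda$ uniformly as $r\to\infty$. Suppose $\lambda'=\sup_T\Lambda>\lambda$. Then a limit of translates of $T$ in $y$ touches $T_{\lambda'}$ from one side. By the strict maximum principle \cite{Si87} it contains $T_{\lambda'}$, which contradicts the behavior as $r\to\infty$. The infimum is treated in the same way. So $T\subset T_\lambda$, and equality follows from the constancy theorem.
\end{proof}

\begin{Lem}\label{lem:decay}
Let $C$ be $C_{3,3}$ or $C_{2,4}$, and let $v$ be a Jacobi field on $\cC\cap B_2$ with $|v|\le r^{-\beta}$. Then $v=c_0\phi+v'$, where $|c_0|\le K$ and $\sup_{B_R}r^\beta|v'|\le KR^{\beta-1}$ for $R\le1$.
\end{Lem}

\begin{proof}
Let $c_0\phi$ be the part of degree $-2$. By (J1) and (J3), $\|v'\|_{L^2(B_R)}\le KR^{n/2-1}$. Every admissible $w$ satisfies
\[
\sup_{B_{1/2}}r^\beta|w|\le2^{-\beta}\sup_{B_1}r^\beta|w|+K\|w\|_{L^2(B_1)}.
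\]
Indeed, by interior estimates a sequence of counterexamples would fail at points with $r\to0$, and rescaling there would contradict Lemma \ref{lem:liouville}(i). So $f(R)=R^{-\beta}\sup_{B_R}r^\beta|v'|$ satisfies $f(R/2)\le f(R)+K/R$. Now iterate.
\end{proof}

\subsection{Disjoint minimizers}
We use two more known facts. In both, $\cC'$ is any nonflat minimizing hypercone in $\R^{n+1}$.

\begin{enumerate}[(D1)]
\item If a minimizer in $\R^{n+1}$ does not cross $\cC'$, and its density at a point $q$ is at least that of $\cC'$ at $0$, then it equals $\cC'$ and $q\in\spine\cC'$. See \cite[Proposition 3.3]{CMS1} and \cite[Lemma B.1]{CMSW}.
\item Given $\eps>0$ there are $\sigma,K>0$ such that $\{r_{\cC'}>4\sigma\}\cap\partial B_1\ne\emptyset$, and every positive Jacobi field $v$ on $\cC'$ satisfies
\[
\inf_{\{r_{\cC'}>2\sigma\}\cap\partial B_1}v\le K\theta^{a-\eps}\inf_{\{r_{\cC'}>\theta\sigma/2\}\cap\partial B_\theta}v\qquad(0<\theta<1).
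\]
Here $a=\alpha_{n-k'}$ with $k'=\dim\spine\cC'$. If $\cC'$ is congruent to the fixed cone $\cC$, one may take $a=\alpha$. See \cite[Section 5 and Lemma C.1]{CMSW}.
\end{enumerate}

\section{Non-concentration relative to a slice}\label{sec:nc}

\subsection{The excess of a pair}
Fix a subspace $V\subset\R^{n+1}$, and let $\pi$ be the orthogonal projection onto $V^\perp$. A \emph{pair} $(\Sigma,\Sigma')$ consists of minimizers for metrics $g,g'$ on a ball, which we take much larger than the balls mentioned below. Put
\[
\hat\Sigma=(\Sigma\cap V^\perp)+V,\qquad \varrho(X)=\varrho_\Sigma(X)+\varrho_\Sigma(\pi X).
\]
Let $D(X)$ be the largest of the distances from $X$ to $\Sigma$, $\Sigma'$ and $\hat\Sigma$. The \emph{excess} of the pair is the scale-invariant quantity
\[
\ex(R)=R^{-1-\beta}\sup\big\{\varrho(X)^\beta\min\{\varrho(X),D(X)\}:\ X\in B_R\cap(\Sigma\cup\Sigma'\cup\hat\Sigma)\big\}.
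\]
The function $R^{1+\beta}\ex(R)$ is nondecreasing. Replacing $\Sigma'$ by $\Sigma$ does not increase $\ex$. If $0\in\sing\Sigma$, then $\ex\le2^{1+\beta}$.

If $\Sigma_j\to T$ and $T$ is $V$-invariant, then $\hat\Sigma_j\to T$, since the regular part of $T$ is transverse to $V^\perp$. More precisely, if $\Sigma_j$ is the normal graph of $u_j$ over the regular part of $T$, then $\hat\Sigma_j$ is the graph of $u_j\circ\pi$.

\begin{Lem}\label{lem:inv}
Let $(\Sigma_j,\Sigma'_j)\to(T,T')$, where $T$ is a cone. If $\ex_j(1)\to0$, then $T$ is $V$-invariant and $T'=T$ in $B_1$. Conversely, if $T=T'$ is $V$-invariant, then $\ex_j(R)\to0$ for each $R$.
\end{Lem}

\begin{proof}
If $\ex_j(1)\to0$, then $T$, $T'$ and the Hausdorff limit of $\hat\Sigma_j$ agree on $B_1\setminus\sing T$. The last set is $V$-invariant, so $V$ is tangent to $T$. For the converse, note that $D\to0$ locally uniformly on the three sets.
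\end{proof}

\begin{Def}
A sequence of pairs is \emph{controlled by} $E_j\to0$ if the following hold.
\begin{enumerate}[(C1)]
\item $\ex_j(2)=O(E_j)$.
\item The metrics converge to the Euclidean one in $C^4$, and both $g_j-g_j'$ and $\nabla_Vg_j$ are $o(E_j)$ in $C^3$.
\item Suppose $Z_j\in V^\perp\cap B_1$, $\varrho_{\Sigma_j}(Z_j)\le s_j\to0$ and $E_j=O(s_j^{1+\beta})$. Then every limit of $(\Sigma_j-Z_j)/s_j$ is congruent to some $T_\lambda$.
\end{enumerate}
\end{Def}

Condition (C3) holds automatically if each $\Sigma_j$ is a Hardt--Simon leaf.

\begin{Prop}\label{prop:nc}
For a controlled sequence, let $X_j\in B_1\cap(\Sigma_j\cup\Sigma_j'\cup\hat\Sigma_j)$ satisfy $\varrho(X_j)\to0$. Then $\varrho(X_j)^\beta\min\{\varrho(X_j),D(X_j)\}=o(E_j)$.
\end{Prop}

\begin{proof}
Suppose not. Put $s_j=\varrho(X_j)$ and $E_j'=E_js_j^{-1-\beta}\ge E_j$. Then $E'_j$ is bounded, and $D(X_j)/s_j\ge cE'_j$. Consider
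\[
\Sigma_j^1=(\Sigma_j-\pi X_j)/s_j,\qquad\Sigma_j^2=(\Sigma_j-X_j)/s_j,\qquad\Sigma_j^3=(\Sigma_j'-X_j)/s_j .
\]
By (C3), $\Sigma^1_j$ converges to some $T$ congruent to a leaf $T_\lambda$. Let $r$ now denote the distance to the axis of $T$. The pair $(\Sigma_j^1,\Sigma_j^1)$ has excess at most $KR^{-1-\beta}$ at radius $R$. By Lemma \ref{lem:inv} and a diagonal argument, the tangent cone of $T$ at infinity is $V$-invariant. Hence so is $T$, and $\hat\Sigma_j^1\to T$.

In the rescaled pictures the weight $\varrho$ is asymptotically at least $\varrho_T\ge cr$. So, for large $j$ and on any compact subset of $\{r\ge K\}$, (C1) places each $\Sigma^i_j$ and $\hat\Sigma^1_j$ within distance $KE'_jr^{-\beta}$ of each other. Lemma \ref{lem:liouville}(ii) gives $\Sigma_j^2,\Sigma_j^3\to T$. The choice of $s_j$ now gives $2\varrho_T(0)=1$, so $0$ is a regular point of $T$. Moreover $D(X_j)/s_j\to0$, and therefore $E_j'\to0$.

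Write $\Sigma^i_j$ as the graph of $u_j^i$ over the regular part of $T$. By (C1),
\[
|u^i_j-u_j^1\circ\pi|\le KE'_jr^{-\beta}
\]
on each compact subset for large $j$, with $K$ independent of the subset. Consider the differences
\[
u_j^i-u_j^1,\qquad u_j^1(\cdot+h_j)-u_j^1\quad(h_j\in V\text{ bounded}).
\]
They solve linear equations that converge to the Jacobi equation of $T$. By (C2), the right-hand sides are $o(E_j')$. After division by $E_j'$, the differences thus converge to Jacobi fields bounded by $Kr^{-\beta}$. These vanish by Lemma \ref{lem:liouville}(i). Hence $u_j^i-u_j^1\circ\pi=o(E_j')$ near $0$, so $D(X_j)/s_j=o(E_j')$. This is a contradiction.
\end{proof}

\begin{Cor}\label{cor:lim}
Suppose a controlled sequence converges in $B_2$ to $(\cC,\cC)$, with $V\subset\spine\cC$. Let $u_j,u_j'$ be the graph functions over $\cC$. Then, in $C^2_{\rm loc}$ on the regular part,
\[
\frac{u_j-u_j\circ\pi}{E_j}\to U,\qquad\frac{u_j'-u_j}{E_j}\to W .
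\]
The functions $W$ and $U(\cdot+h)-U$, for $h\in V$, are admissible Jacobi fields. Also $r^\beta(|U|+|W|)\le K\limsup\ex_j(2)/E_j$, and
\begin{equation}\label{eq:strong}
\limsup_j\ex_j(1)/E_j\le K\sup_{\cC\cap B_1}r^\beta(|U|+|W|).
\end{equation}
\end{Cor}

\begin{proof}
As above, Schauder estimates bound $u_j'-u_j$ and $u_j(\cdot+h)-u_j$ by $O(E_j)$ in $C^4_{\rm loc}$. The derivative of the second difference controls the oscillation of $\nabla u_j$ along $V$. The difference itself controls the average of $\partial_eu_j$, for $e\in V$, along segments. So
\begin{equation}\label{eq:tiltbound}
\partial_eu_j=O(E_j)\quad\text{in }C^3_{\rm loc},
\end{equation}
and the convergence follows. So far we have not used (C3). Points where $\varrho$ stays positive contribute at most the right side of \eqref{eq:strong}. The other points contribute nothing, by Proposition \ref{prop:nc}.
\end{proof}

\subsection{Necks}
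The next lemma will verify (C3) when $V$ is smaller than the spine. In it, $C$ is $C_{3,3}$ or $C_{2,4}$, and $\ex^\lambda$ is the excess of the pair $(T_\lambda,\Sigma')$ with $V=\spine\cC$.

\begin{Lem}\label{lem:neck}
Let $\Sigma'_j$ be minimizers for metrics within $o(\delta_j)$ of the Euclidean one in $C^4$, where $\delta_j\to0$. Suppose that $\ex^0_j(4)=O(\delta_j)$, and that the graph functions over $\cC$, divided by $\delta_j$, converge to $[P]$. Let $Y_j\to Y$ be points of $\spine\cC$ with $|Y|\le1$ and $P(Y)\ne0$. If $\delta_j^{1/3}\le t_j\to0$, then $(\Sigma'_j-Y_j)/t_j$ converges to some $T_\lambda$ with $|\lambda|\approx\lim\delta_j/t_j^3$.
\end{Lem}

\begin{proof}
\emph{Step 1: changing the leaf.} Consider any sequence with $\lambda_j,E_j\to0$, $\ex_j^{\lambda_j}(2)\le E_j$, and metric errors $o(E_j)$. Write its limit as $W=c_0\phi+W'$, as in Lemma \ref{lem:decay}, and put $\lambda_j'=\lambda_j+c_0E_j$.

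We claim that $\ex_j^{\lambda'_j}(1)=O(E_j)$. The two weights are comparable to $r+|\lambda_j|^{1/3}$ and $r+|\lambda'_j|^{1/3}$. These differ by $O(E_j^{1/3})=o(E_j^{1/(1+\beta)})$. Points of weight $O(E_j^{1/(1+\beta)})$ contribute $O(E_j)$ trivially. At the other points the weights are comparable, and the two leaves are within $KE_j\varrho^{-2}$ of each other. The triangle inequality proves the claim.

The limit for the new pairs is $W'$. So \eqref{eq:strong} and Lemma \ref{lem:decay} give
\begin{equation}\label{eq:neckstep}
\limsup_j\ex_j^{\lambda'_j}(2\vartheta)/E_j\le K\vartheta^{-2}\qquad(0<\vartheta\le1/4).
\end{equation}
Fix $\vartheta$ with $K\vartheta^{-2}<\vartheta^{-5/2}$. Arguing by contradiction, we find $\eps_1>0$ with the following property. If $|\lambda|+E\le\eps_1$, $\ex^\lambda(2)\le E$, and the metric error is at most $\eps_1E$, then
\[
\ex^{\lambda'}(2\vartheta)\le\vartheta^{-5/2}E\quad\text{for some $\lambda'$ with }|\lambda'-\lambda|\le KE.
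\]

\emph{Step 2: iteration.} Translate $Y_j$ to the origin and omit the index $j$. The part of degree $-2$ of $[P(\cdot+Y)]$ is $P(Y)\phi$. Fix a small $s_0$ and put $\lambda_0=P(Y)\delta$. By \eqref{eq:neckstep}, $\ex^{\lambda_0}(2s_0)\le K\delta s_0^{-2}$ for large $j$.

Put $s_i=s_0\vartheta^i$. Dilation by $1/s_i$ multiplies the leaf parameter by $s_i^{-3}$. So Step 1 yields numbers $\lambda_i$ with
\[
\ex^{\lambda_i}(2s_i)\le K\delta s_0^{1/2}s_i^{-5/2},\qquad|\lambda_{i+1}-\lambda_i|\le K\delta(s_0s_i)^{1/2}.
\]
For small $s_0$ we have $|\lambda_i-\lambda_0|\le|\lambda_0|/2$ throughout. The iteration therefore continues while $s_i\ge L\delta^{1/3}$, for a large fixed $L$. In that range the excess is $O(\delta^{1/6})$.

Choose $i$ in this range with $s_i\approx t_j$. The limit in the statement then agrees with a leaf $T_\lambda$ as described, in a ball that meets this leaf. Hence it equals $T_\lambda$.
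\end{proof}

\section{Minimizers near a standard point}\label{sec:point}

Let $\sF$ be as in Theorem \ref{thm:family}. Fix a standard point $p\in\Sigma\in\sF$ that has a tangent cone $\cC=C\times\R^k$ with $k\ge n-8$. Thus
\begin{equation}\label{eq:std}
\text{a tangent cone at $p$ with spine of dimension $\ge n-8$ is congruent to $\cC$.}
\end{equation}
We use normal coordinates centered at $p$, and rotate them freely. Constants may depend on $p$.

Fix $\sigma_1>0$ so small that $\{r_{\cC'}>\sigma_1\}$ meets $B_1$ for every minimizing hypercone $\cC'$. For a function $f$ on $\Sigma$, put
\[
\|f\|_R=\sup_{\Sigma\cap B_R}(r_\Sigma/R-\sigma_1)_+|f| .
\]
The same formula on $\cC$ defines a norm on Jacobi fields, by analyticity.

Let $\Theta(p')$ denote the density at $p'$ of the leaf through $p'$. Given $\rho_j\to0$, a sequence $p_j'\in\Sigma^{(j)}\in\sF$ is \emph{comparable} if $p_j'\in B_{\rho_j}$ and $\liminf\Theta(p_j')\ge\Theta(p)$.

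\begin{Lem}\label{lem:comp}
For a comparable sequence and any $t_j\to0$, every limit of $(\Sigma^{(j)}-p_j')/t_j$ is a cone. If $t_j\ge\rho_j$, this cone is $\lim\Sigma/t_j$, and $\lim p'_j/t_j$ lies in its spine.
\end{Lem}

\begin{proof}
For $t_j\ge\rho_j$ use (D1). In particular, the density ratio of $\Sigma^{(j)}$ at $p_j'$ and radius $\rho_j$ tends to $\Theta(p)$. The case $t_j\le\rho_j$ then follows from the monotonicity formula.
\end{proof}

\subsection{Frames}
A \emph{frame} $F=(V,\bA)$ consists of a subspace $V$ and a linear map $e\mapsto\bA_e$ from $V$ to $\mathfrak{so}(n+1)$, such that $\bA_ee'=\bA_{e'}e$. Its chart is
\[
\Psi_F(z+w)=z+w+\bA_wz+\tfrac12\bA_ww\qquad(z\in V^\perp,\ w\in V).
\]
We use the chart at radii up to $\rho_F=\rho_0/(1+|\bA|)$, where $\rho_0>0$ is a small constant. For $e\in V$ we have $\partial_e\Psi_F(X)=e+\bA_eX$. Since $\bA_w$ is skew,
\begin{equation}\label{eq:metric}
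\Psi_F^*g=g_{\rm Eucl}+\mathcal L(z)+O(|X|^2/\rho_F^2),
\end{equation}
with the corresponding bounds on derivatives. Here $\mathcal L$ is linear, $|\mathcal L|\le K|\bA|$, and $\mathcal L$ does not depend on $w$.

Let $\nu$ be the Euclidean unit normal of $\Sigma$. Given an exponent $A$, define
\begin{align*}
\tau_F(R)&=\sup_{e\in V,\,|e|=1}\|\langle e+\bA_eX,\nu\rangle\|_R,\\
M_F(\rho)&=\max\Big\{(\rho/\rho_F)^A,\ \sup_{\rho\le R\le\rho_F}(\rho/R)^A\tau_F(R)\Big\}.
\end{align*}
We write $\tau_V$ when $\bA=0$.

\subsection{Linearization at all scales}
Let $\rho_j\to0$. We consider two kinds of pairs, dilated by $1/\rho_j$.

\begin{enumerate}[(a)]
\item The pair $(\cC_j,\Sigma)$, where $\cC_j$ is congruent to $\cC$ and carries the Euclidean metric, and $V=\spine\cC_j$. Put $R_j^*=\rho_0/\rho_j$.
\item The pair $(\Psi^{-1}\Sigma,\ \Psi^{-1}\Sigma^{(j)}-\Psi^{-1}p_j')$, where $\Psi=\Psi_{F_j}$, $\dim V\ge n-8$, and $p_j'$ is comparable. Put $R_j^*=\rho_{F_j}/\rho_j$. Write $\Psi^{-1}(p_j')/\rho_j=b_j+\xi_j$, with $b_j\in V$ and $\xi_j\perp V$.
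\end{enumerate}

After rotations, $V$ does not depend on $j$. Assume that $R_j^*\to\infty$, and that the pairs converge to $(\cC,\cC)$ with $V\subset\spine\cC$. Fix $A\in(0,2)$ with $1+A\notin\cD$, and $\kappa>0$ with $[1-\kappa,1)\cap\cD=\emptyset$. Put
\[
\omega(R)=\max\{R^A,R^{-\kappa}\},\qquad H_j=\sup_{0<R\le R_j^*}\ex_j(R)/\omega(R).
\]
The excess is bounded, and $\omega\to\infty$ at both ends. So $H_j\to0$ by Lemma \ref{lem:inv}.

\begin{Lem}\label{lem:allscales}
Let $N_j\to0$ satisfy $N_j\ge\max\{H_j,(R_j^*)^{-A}\}$. If the frames have $\bA\ne0$, assume also that $|\xi_j|=O(N_j)$. Assume that (C3) follows from (C1) and (C2) for all dilates of these pairs to scales $o(R_j^*)$. Then Corollary \ref{cor:lim}, with $E_j=N_j$, gives limits $U,W$ on all of $\cC$, and:
\begin{enumerate}[(i)]
\item $U=\sum U_d$ and $W=\sum W_d$ are finite sums of homogeneous functions of degrees $d\in\cD\cap[1,1+A]$, with $W_d\in\cJ_d$ and $\partial_eU_d\in\cJ_{d-1}$ for $e\in V$.
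\item If $N_j=H_j$ and $N_j(R_j^*)^A\to\infty$, then $(U,W)\ne(0,0)$.
\end{enumerate}
\end{Lem}

\begin{proof}
By \eqref{eq:metric}, the errors in (C2) at scale $R$ are $O((1+R)^2/R_j^{*2})$. If $\bA\ne0$ there is a further term $O(|\xi_j|/R_j^*)$. For $R=o(R_j^*)$ these errors are $o(N_j\omega(R))$. So Corollary \ref{cor:lim} applies on every ball, and
\[
\sup_{B_R}r^\beta(|U|+|W|)\le KR^{1+\beta}\omega(R).
\]

(i) For $W$ this follows from (J1). The fields $U(\cdot+h)-U$ lie in the finite-dimensional space $\bigoplus_{d\le1+A}\cJ_d$, and hence so does $\partial_eU$. Since $U=0$ on $V^\perp$, integration writes $U$ as a finite sum of homogeneous functions with degrees in $1+\cD\subset\cD$. The growth bound restricts these degrees as claimed.

(ii) Choose $R_j$ with $\ex_j(R_j)\ge E_j/2$, where $E_j=N_j\omega(R_j)$. The excess is bounded, so $E_j$ is bounded and $R_j=o(R_j^*)$. If $R_j\approx1$, we conclude by \eqref{eq:strong}.

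Otherwise $R_j\to\infty$ or $R_j\to0$; let $a=A$ or $a=-\kappa$ accordingly. Dilate by $1/R_j$. The new pairs satisfy
\[
\ex_j(1)\ge E_j/2,\qquad\ex_j(R)\le E_jR^a\quad\text{for each fixed $R$ and large $j$}.
\]
By Lemma \ref{lem:comp}, they converge to a pair of cones. Let $R$ tend slowly to $0$ or $\infty$, so that $R^a\to0$. Lemma \ref{lem:inv} then shows that the two cones are equal and $V$-invariant. By its converse part, $E_j\to0$. By \eqref{eq:std}, the cone is congruent to $\cC$.

Corollary \ref{cor:lim} now yields a nonzero limit. By the proof of (i), this limit is homogeneous of degree $1+a$, and its degree lies in $\cD$. But $1+a\notin\cD$.
\end{proof}

\subsection{Fast and slow points}
The following is a version of the dichotomy in \cite[Section 4]{CMSW}, with the sup-norm bounds that we need.

\begin{Prop}\label{prop:fastslow}
Let $C$ be $C_{3,3}$ or $C_{2,4}$. One of the following holds.

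\emph{Fast.} For each small $\rho$ there is a $k$-plane $V$ with $\tau_V(R)\le K\rho^{7/20}(R/\rho)^{2/5}$ for $\rho\le R\le\rho_0$.

\emph{Slow.} Whenever $\rho_j\to0$ and $\Sigma/\rho_j\to\cC$, there are, along a subsequence, congruent cones $\cC_j\to\cC$, numbers $c\rho_j^{2/5}\le\delta_j\to0$, and a cubic form $P\ne0$, such that:
\begin{enumerate}[(S1)]
\item the graph function of $\Sigma/\rho_j$ over $\cC_j$, divided by $\delta_j$, converges to $[P]$;
\item $(\cC_j,\Sigma/\rho_j)$ has excess $O(\delta_j)$ on each fixed ball, for each $\beta\in(2,\frac52)$;
\item $\tau_{\spine\cC_j}(R\rho_j)\le K\delta_jR^{2/5}$ for $1\le R\le\rho_0/\rho_j$.
\end{enumerate}
\end{Prop}

\begin{proof}
For $\cC'$ congruent to $\cC$, put
\[
\delta_{\cC'}(\rho)=\max\Big\{(\rho/\rho_0)^{2/5},\ \sup_{\rho\le R\le\rho_0}(\rho/R)^{2/5}R^{-1}\|\dist(\cdot,\cC')\|_R\Big\},
\]
and let $\delta(\rho)=\min_{\cC'}\delta_{\cC'}(\rho)$. Along a sequence $\rho_j\to0$, we have $\delta(\rho_j)\to0$ exactly when the tangent cone is congruent to $\cC$.

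Suppose $\delta_j=\delta(\rho_j)\to0$ and $\delta_{\cC_j}(\rho_j)=O(\delta_j)$. Apply Lemma \ref{lem:allscales} to pairs of kind (a), with $A=2/5$. Here $U=0$. If $H_j/\delta_j\to\infty$, then taking $N_j=H_j$ gives $\|W\|_1=0$, contradicting (ii). So $H_j=O(\delta_j)$. This gives (S2), and interior estimates give (S3).

By (i) and (J3), the limit normalized by $\delta_j$ is $[P]$ plus a rotation field, with $P$ cubic. Rotating $\cC_j$ by an angle $O(\delta_j)$ removes the rotation field and gives (S1). Any cone within $O(\delta_j)$ of $\cC_j$ leads to $[P]$ plus some rotation field. Hence, for fixed $\theta\in(0,1)$ and large $j$,
\begin{equation}\label{eq:P}
c|P|\,\delta_j\le\delta(\theta\rho_j)\le K(|P|+\theta^{2/5})\,\delta_j ,
\end{equation}
with $c,K$ independent of $\theta$.

Fix a small $\theta$, and call $\rho$ \emph{slow} if $\delta(\theta\rho)>\theta^{7/20}\delta(\rho)$. We claim that if $\rho$ is small and slow, then $\theta\rho$ is slow. Take a sequence $\rho_j\to0$ of slow radii. If $\delta_j\to0$, then \eqref{eq:P} gives $P\ne0$ and $\delta(\theta\rho_j)\le2K|P|\delta_j$. Applying \eqref{eq:P} with $\theta^2$, we get
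\[
\delta(\theta^2\rho_j)\ge\frac c{2K}\,\delta(\theta\rho_j)>\theta^{7/20}\delta(\theta\rho_j).
\]
If $\delta_j\not\to0$, then $\delta(R\rho_j)$ has a positive limit independent of $R$, because tangent cones are dilation invariant. In both cases $\theta\rho_j$ is slow for large $j$, which proves the claim.

If no $\theta^i$ with $i$ large is slow, then $\delta(\rho)=O(\rho^{7/20})$, and the tilt estimate above gives the fast alternative. Otherwise all such radii are slow, and $P\ne0$ along every sequence of them with $\delta\to0$. Any radius is within a factor $\theta$ of some $\theta^i$, so the slow alternative follows.
\end{proof}

In the slow case, split a vector as $e=e^x+e^y$ with $e^y\in\spine\cC_j$. By (S1), on compact subsets of the regular part,
\begin{equation}\label{eq:nu}
\langle e,\nu\rangle=\langle e^x,\nu_\cC\rangle-\delta_j[\partial_{e^y}P]+o(|e^x|+\delta_j|e^y|).
\end{equation}
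Let $V(P)=\{e\in\R^k:\partial_eP=0\}$, a proper subspace of the spine. Suppose $V_j\to V$ are $(k-1)$-planes along which $\langle e,\nu\rangle=o(\delta_j)$ on some fixed open set. Then \eqref{eq:nu} and (J3) give
\begin{equation}\label{eq:y1}
V=V(P)=\spine\cC\cap\{y_1=0\},\qquad P=c_0y_1^3,\quad c_0\neq0,
\end{equation}
for a suitable coordinate $y_1$.

\begin{Lem}\label{lem:tame}
For dilates of pairs of kind (b) to scales $o(R_j^*)$, conditions (C1) and (C2) imply (C3) in each of these cases:
\begin{enumerate}[(i)]
\item $\dim V=k$;
\item $p$ is slow, $\dim V=k-1$ and $\bA=0$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $Z_j,s_j$ be as in (C3). Then $\ex_j(Rs_j)\le KR^{-1-\beta}$ for $1\le R\le2/s_j$.

Suppose first that $|Z_j|=O(s_j)$. The limit is then a translate of a tangent cone at $p$. This cone is $V$-invariant by Lemma \ref{lem:inv}, so it is congruent to $\cC$ by \eqref{eq:std}.

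Otherwise, dilate so that $|Z_j|=1$. We still have $s_j\to0$, and $\ex_j(2)=O(s_j^{1+\beta})$. As before, $\Sigma_j$ converges to a $V$-invariant cone, which we may take to be $\cC$. The limit $Z$ of $Z_j$ is a singular point of $\cC$ and a unit vector in $V^\perp$. This is impossible in case (i).

In case (ii), take $\cC_j,\delta_j,P$ from Proposition \ref{prop:fastslow} at this scale. Let $Y_j$ be the projection of $Z_j$ to $\spine\cC_j$, and fix $\beta'\in(2,\beta)$. There are two possibilities.

If $\delta_j=o(s_j^{1+\beta'})$, put $t_j=s_j+|Z_j-Y_j|$. By (S2) with exponent $\beta'$, we have $(\Sigma_j-Y_j)/t_j\to\cC$.

If not, then $s_j^{1+\beta}=o(\delta_j)$. By \eqref{eq:tiltbound}, $\langle e,\nu\rangle=o(\delta_j)$ for $e\in V$. So \eqref{eq:y1} holds, and $P(Z)\ne0$. Put $t_j=s_j+|Z_j-Y_j|+\delta_j^{1/3}$. Lemma \ref{lem:neck} gives $(\Sigma_j-Y_j)/t_j\to T_\lambda$, with $|\lambda|^{1/3}\approx\lim\delta_j^{1/3}/t_j$.

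In either case, the relations $\varrho_{\Sigma_j}(Z_j)\le s_j$ and $\varrho_{T_\lambda}\approx r+|\lambda|^{1/3}$ force $s_j\approx t_j$. This proves (C3).
\end{proof}

\subsection{Comparing two leaves}
We use three types of frames. In each, $1+A\notin\cD$.
\begin{center}
\begin{tabular}{c|c|c|c|l}
type&$\ell=\dim V$&$\bA$&$A$&used at\\ \hline
I&$k$&$0$&in $(0,1)$&any standard point\\
II&$k$&arbitrary&$7/5$&fast points\\
III&$k-1$&$0$&$4/5$&slow points
\end{tabular}
\end{center}

For $p'\in\Sigma'\in\sF$, and $\sigma$ as in (D2), define the separation
\[
d(\rho,p')=\rho^{-1}\dist\big(\Sigma',\ \{r_\Sigma>\sigma\rho\}\cap\partial B_\rho\big).
\]

Let $F_j$ be frames of one type, and suppose $M_{F_j}(\rho_j)\le M_j\to0$. Then $\lim\Sigma/\rho_j$ is $V$-invariant, so we may take it to be $\cC$. For type III we assume in addition that $M_j=o(\delta_j)$, so that \eqref{eq:y1} holds. Put
\[
\cZ={\rm Trl}\ \text{ for types I and II},\qquad\cZ={\rm Trl}\oplus\R[y_1^2]\ \text{ for type III}.
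\]

\begin{Prop}\label{prop:two}
Along a subsequence, $\langle e+\bA_eX,\nu\rangle/M_j\to-\partial_eU$ for $e\in V$, where $U$ is as in Lemma \ref{lem:allscales}(i). For every comparable sequence $p_j'$ we have $d(\rho_j,p_j')=O(M_j)$. Moreover, every limit $b$ of $p_j'/\rho_j$ lies in $V$ and satisfies
\begin{equation}\label{eq:b}
U(\cdot+b)-U\in\R\phi+\cZ+\bigoplus_{d\ge1}\cJ_d .
\end{equation}
\end{Prop}

\begin{proof}
Use the pairs of kind (b); the choice $p_j'=p$ is allowed. For types I and II, Lemma \ref{lem:comp} gives $b\in\spine\cC=V$.

For type III, first apply the type I case with $A=4/5$, the planes $\spine\cC_j$, and $K\delta_j$ in place of $M_j$. This is allowed by (S3). Here $\partial_eU$ is a fixed multiple of $[\partial_eP]$. So the part of degree $0$ of \eqref{eq:b} shows that
\begin{equation}\label{eq:first}
b\in V(P),\qquad d(\rho_j,p_j')=O(\delta_j).
\end{equation}
This conclusion does not use $M_j=o(\delta_j)$. By \eqref{eq:y1}, again $b\in V$. Thus $\xi_j\to0$ in all cases.

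Let $n_j=\|\langle\xi_j,\nu\rangle\|_{\rho_j}$. If $\xi_j\ne0$, then $\langle\xi_j,\nu\rangle/n_j$ converges to a nonzero element of $\cZ$. For types I and II this is clear, and $n_j\approx|\xi_j|$. For type III it follows from \eqref{eq:nu} and \eqref{eq:y1}, since $\xi_j\perp V$.

Apply Lemma \ref{lem:allscales} with $N_j=\max\{H_j,M_j,n_j\}$, using Lemma \ref{lem:tame}. The field $e+\bA_eX$ agrees with the coordinate field of $\Psi$ up to $O(|X|^2/\rho_F^2)$. Therefore
\begin{equation}\label{eq:tiltlim}
\langle e+\bA_eX,\nu\rangle/N_j\to-\partial_eU.
\end{equation}

Let $v_j$ be the graph function of $\Psi^{-1}(\Sigma)/\rho_j-b_j-\xi_j$. Translating first by $b_j$ and then by $\xi_j$, we find
\[
(v_j-u_j)/N_j\to U(\cdot+b)-U+\zeta,\qquad\zeta=-\lim\langle\xi_j,\nu\rangle/N_j\in\cZ .
\]
The leaves $\Sigma$ and $\Sigma^{(j)}$ are disjoint or equal, so $u_j'-v_j$ does not change sign. By (J2), $(u_j'-v_j)/N_j\to c_0\phi$ for some $c_0$. Hence
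\begin{equation}\label{eq:W}
W=U(\cdot+b)-U+\zeta+c_0\phi .
\end{equation}

Suppose $N_j/M_j\to\infty$. Then $\partial_eU=0$ by \eqref{eq:tiltlim}, so $U=0$. The left side of \eqref{eq:W} has degrees $\ge1$ and the right side has degrees $\le0$. So $W=\zeta=0$. Then $n_j=o(N_j)$, so $N_j=H_j$. This contradicts Lemma \ref{lem:allscales}(ii).

Thus $N_j\approx M_j$. The claims follow from \eqref{eq:tiltlim}, \eqref{eq:W} and $u'_j-v_j=O(N_j)$.
\end{proof}

\section{The dichotomy at one scale}\label{sec:step}

Fix a type that may be used at $p$. Let $M(\rho)$ be the infimum of $M_F(\rho)$ over frames of that type. Along a sequence, $M(\rho_j)\to0$ exactly when the tangent cone is congruent to $\cC$. Put $S_\eta(p)=\{p':\Theta(p')>\Theta(p)-\eta\}$.

\begin{Prop}\label{prop:step}
Given $\eps>0$, there is $K$ such that for each $\theta\in(0,\frac12)$ there is $\eta>0$ with the following property. For every $\rho<\eta$, one of the triples
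\[
(D,a,\gamma)=(k',\alpha_{n-k'},0)\ \text{ with }k'\le n-9,\qquad(\ell,\alpha,A),\qquad(\ell-1,\alpha,0)
\]
satisfies all of the following.
\begin{enumerate}[(i)]
\item $S_\eta(p)\cap B_\rho$ is covered by $K\theta^{-D}$ balls of radius $\theta\rho/2$.
\item $d(\rho,p')\le K\theta^{1+a-\eps}d(\theta\rho,p')$ for $p'\in S_\eta(p)\cap B_{\theta\rho}$.
\item $M(\theta\rho)\le K\theta^\gamma M(\rho)$.
\item $d(\rho,p')\le M(\rho)/\eta$ for $p'\in S_\eta(p)\cap B_\rho$.
\end{enumerate}
At fast points the first kind of triple is not needed.
\end{Prop}

\begin{proof}
Let $\rho_j<\eta_j\to0$. It suffices to find one triple that works along a subsequence. Let $\cC'=\lim\Sigma/\rho_j$, and let $\cB$ be the Hausdorff limit of $(S_{\eta_j}(p)\cap B_{\rho_j})/\rho_j$. By Lemma \ref{lem:comp}, $\cB\subset\spine\cC'$. For (i) it suffices to cover $\cB$ by $K\theta^{-D}$ balls of radius $\theta/4$.

For (ii), let $p_j'\notin\Sigma$ be comparable. Both leaves converge to $\cC'$. By the Harnack inequality, their normalized difference converges to a positive Jacobi field. So (D2) gives (ii), with $a=\alpha$ if $\cC'$ is congruent to $\cC$, and with $a=\alpha_{n-\dim\spine\cC'}$ otherwise.

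Now choose frames $F_j$ with $M_j:=M_{F_j}(\rho_j)\le2M(\rho_j)$.

\emph{Case 1: $\cC'$ is not congruent to $\cC$.} This does not occur at fast points. Here $k'=\dim\spine\cC'\le n-9$, which gives (i). Also $M_j\ge c$, which gives (iv). The limit of $\tau_{F_j}(R\rho_j)$ is independent of $R$, which gives (iii).

From now on $\cC'=\cC$. For type III, (S3) gives $M_j=O(\delta_j)$.

\emph{Case 2: type III and $M_j\approx\delta_j$.} Suppose $\dim V(P)=k-1$. Transport $V(P)$ into $\spine\cC_j$. By \eqref{eq:nu}, the tilt of this plane is $o(\delta_j)$ at each fixed multiple of $\rho_j$. Together with (S3), this gives $M(\rho_j)=o(\delta_j)$, a contradiction.

So $\dim V(P)\le\ell-1$, and \eqref{eq:first} gives (i) and (iv) for the last triple. For $e$ in the plane of $F_j$, \eqref{eq:nu} shows that $\langle e,\nu\rangle/M_j$ converges to a field of degree $0$. This gives (iii).

In all remaining cases, Proposition \ref{prop:two} applies. It gives (iv) and $\cB\subset V$. The fields $\partial_eU$, for $|e|=1$, have degrees in $[0,A]$ and satisfy $\|\partial_eU\|_1\le1$. So they are bounded independently of $\theta$, and (iii) holds with $\gamma=0$. It remains to show that either $\cB$ lies in a hypersurface of $V$, or (iii) holds with $\gamma=A$.

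\emph{Case 3: type I, or type III with $M_j=o(\delta_j)$.} Suppose first that $\partial_eU\notin\cZ$ for some $e\in V$. Let $U_d$ be the top-degree part of $U$. Then $\{b\in V:\partial_bU_d\in\cZ\}$ is a proper subspace of $V$. The part of $U(\cdot+b)-U$ of degree $d-1\in[0,1)$ is $\partial_bU_d$. By \eqref{eq:b}, this subspace contains $\cB$. So the last triple works.

Suppose now that $\partial_eU\in\cZ$ for all $e\in V$. There are vectors $\xi_j(e)\to0$, linear in $e$, such that
\[
\langle\xi_j(e),\nu\rangle/M_j\to\partial_eU,\qquad\|\langle\xi_j(e),\nu\rangle\|_{R\rho_j}\le K|e|M_jR^A\quad(R\ge1).
\]
For a translation field, take $M_j$ times the translation vector. For $[y_1^2]$, take a vector in $\spine\cC_j$ of length $O(M_j/\delta_j)$ whose direction tends to the $y_1$-axis, and use \eqref{eq:nu} and (S3).

The plane $\{e+\xi_j(e)\}$ has tilt $o(M_j)$ at radii in $[\theta\rho_j,\rho_j]$. At radius $R\rho_j\ge\rho_j$ its tilt is at most $KM_jR^A$. Thus $M(\theta\rho_j)\le K\theta^AM_j$, and the second triple works.

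\emph{Case 4: type II.} By (J3),
\[
\partial_eU=\langle a_e+\bB_eX,\nu_\cC\rangle+[\partial_eQ].
\]
Here $Q$ is the sum of a cubic and a quartic form, and $a_e\in V^\perp$ and $\bB_e\in\mathfrak{so}(n+1)$ are linear in $e$. We may choose $\bB_e$ with $\bB_eV\subset V^\perp$. The symmetry of $\partial_e\partial_{e'}U$ then gives $\bB_ee'=\bB_{e'}e$.

Suppose $Q\ne0$. By \eqref{eq:b}, the polynomial $Q(\cdot+b)-Q$ has no quadratic part, that is, $\nabla^2Q(b)=0$. So $\cB$ lies in the zero set of a nonzero polynomial of degree at most $2$. Within the unit ball, such a set is covered by $K\theta^{-(k-1)}$ balls of radius $\theta/4$ (see \cite{YC}). The last triple works.

Suppose $Q=0$. Choose rotations $O_j=I+O(M_j)$ with $O_je=e+M_ja_e+O(M_j^2)$ for $e\in V$. Define a frame $F_j'$ by
\[
V'=O_jV,\qquad\bA'_{O_je}=O_j\big(\bA_e+M_j\rho_j^{-1}\bB_e\big)O_j^{-1}.
\]
In the undilated coordinates, at $|X|\le R\rho_j$ with $1\le R\le R_j^*$,
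\[
O_je+\bA'_{O_je}X=e+\bA_eX+M_j\big(a_e+\bB_eX/\rho_j\big)+o(M_jR).
\]
So the new tilt is $o(M_j)$ at radii in $[\theta\rho_j,\rho_j]$, and at most $KM_jR^A$ at radius $R\rho_j\ge\rho_j$. Also $\rho_j/\rho_{F_j'}\le\rho_j/\rho_{F_j}+KM_j$, so $(\rho_j/\rho_{F'_j})^A\le KM_j$. Hence $M(\theta\rho_j)\le K\theta^AM_j$, and the second triple works.
\end{proof}

If no tangent cone at $p$ has spine of dimension $\ge n-8$, we put $M\equiv1$. The proof of (ii) and Case 1 then show that the proposition holds with the first kind of triple alone.

\section{Proof of Theorem \ref{thm:family}}\label{sec:proof}

\subsection{A covering lemma}

\begin{Lem}\label{lem:cover}
Let $\mathcal S$ be a set of points on leaves of $\sF$, and let $d_0\in\R$. Suppose that for each $p\in\mathcal S$ and $\eps>0$ there are a rational $\theta>0$ with $\theta^\eps\le1/(n+1)$, numbers $\eta,K,j_0$, and integers $0\le D_j\le n$, such that for all $J\ge j_0$:
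\begin{enumerate}[(1)]
\item $S_\eta(p)\cap B_{\theta^J}(p)$ is covered by $\theta^{-D_J-\eps}$ balls of radius $\theta^{J+1}/2$;
\item on this set, $|\fT-\fT(p)|\le K\theta^{D_{j_0}+\dots+D_{J-1}-(d_0+\eps)J}$.
\end{enumerate}
Then for almost every $t$, the set $\mathcal S\cap\fT^{-1}(t)$ is empty if $d_0<0$, and otherwise has dimension at most $d_0$.
\end{Lem}

\begin{proof}
Fix $\eps$. After a countable decomposition, we may assume that $\theta,\eta,K,j_0$ do not depend on $p$, that $\Theta$ varies by less than $\eta$ on $\mathcal S$, and that $\operatorname{diam}\mathcal S<\theta^{j_0}$. Then $\mathcal S\subset S_\eta(p)$ for every $p\in\mathcal S$.

Sort the points by their pattern $(D_{j_0},\dots,D_{J-1})$. There are at most $\theta^{-\eps J}$ patterns. By (1) and induction, the points with a given pattern are covered by $\theta^{-\sum D_j-\eps J}$ balls of radius $\theta^J$ centered at such points. By (2), the values of $\fT$ on the part of $\mathcal S$ in each ball lie in an interval of length $2K\theta^{\sum D_j-(d_0+\eps)J}$.

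Let $\mathcal N_J(t)$ be the number of these intervals, over all patterns, that contain $t$. Then $\int\mathcal N_J\,dt\le2K\theta^{-(d_0+3\eps)J}$. So for almost every $t$,
\[
\sum_J\theta^{(d_0+4\eps)J}\mathcal N_J(t)<\infty .
\]
The set $\mathcal S\cap\fT^{-1}(t)$ is covered by $\mathcal N_J(t)$ balls of radius $\theta^J$. It is therefore empty if $d_0+4\eps<0$, and otherwise has dimension at most $d_0+4\eps$. Let $\eps\to0$.
\end{proof}

\subsection{Summing over scales}
Let $p$ be standard and let $\eps>0$. At fast and slow points, use frames of types II and III respectively. At the other points use type I with $A>1-\eps$, or $M\equiv1$ as explained above.

In Proposition \ref{prop:step}, choose a rational $\theta$ with $\max\{K,n+1\}\le\theta^{-\eps}$. Apply the proposition at the radii $\theta^j$, $j\ge j_0$, and let $(D_j,a_j,\gamma_j)$ be the resulting triples. Part (i) gives hypothesis (1) of Lemma \ref{lem:cover}.

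Let $p'\in S_\eta(p)\cap B_{\theta^J}$. Since $\fT$ is Lipschitz and constant on leaves, $|\fT(p')-\fT(p)|\le K'd(\theta^{j_0},p')$. Parts (ii), (iv) and (iii) then give
\begin{equation}\label{eq:sum}
|\fT(p')-\fT(p)|\le K'\theta^{\sum(1+a_j-2\eps)}M(\theta^J),\qquad M(\theta^J)\le K'\theta^{\sum(\gamma_j-\eps)}.
\end{equation}
The sums run over $j_0\le j<J$, and $K'$ does not depend on $J$. So hypothesis (2) holds, with a fixed multiple of $\eps$, whenever $d_0$ bounds $D-1-a-\gamma$ for all triples that occur. Up to $\eps$, these numbers are bounded as follows.

\begin{center}
\begin{tabular}{l|l}
triples&bound for $D-1-a-\gamma$\\ \hline
$k'\le n-9$&$n-10-\alpha_9<n-11.4$\\
type I, $m=8$&$k-2-\alpha\le n-10-\alpha_8<n-11.4$\\
type I, $m=7$, $C$ not quadratic&$k-2-\alpha\le n-11-\Delta$\\
type III&$\max\{k-4-\frac45,\ k-5\}=n-11.8$
\end{tabular}
\end{center}

It remains to treat fast points, where $k=n-7$ and every $a_j$ equals $2$. Let $J_1$ be the number of steps with triple $(k,2,\frac75)$. The other steps have triple $(k-1,2,0)$, so
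\[
\sum D_j=(k-1)(J-j_0)+J_1 .
\]
By \eqref{eq:sum}, $M(\theta^J)\le K'\theta^{7J_1/5-\eps J}$. By Proposition \ref{prop:fastslow}, also $M(\theta^J)\le K'\theta^{7J/20}$. The geometric mean of these bounds, with weights $\frac57$ and $\frac27$, gives
\[
M(\theta^J)\le K'\theta^{J_1+J/10-\eps J}.
\]
Hence
\[
|\fT(p')-\fT(p)|\le K'\theta^{3J+J_1+J/10-3\eps J}\le K''\theta^{\sum D_j-(n-11.1+3\eps)J}.
\]

So Lemma \ref{lem:cover} applies to the standard points with $d_0=n-11-\epsilon_*$, and to the quadratic points with $d_0=n-11.1$. For $n=11$ both numbers are negative. This proves Theorem \ref{thm:family}.\qed

\section{Proofs of Theorems \ref{thm:plateau} and \ref{thm:homology}}

We use the constructions of \cite[Sections 8 and 9]{CMSW}. After preliminary small perturbations, which reduce to a unique minimizer of multiplicity one, they produce arbitrarily small deformations $\Gamma_t$ or $g_t$, $t\in[0,1]$, with the following property. There is an open set that contains all singular points of the corresponding minimizers, and on which the metric does not depend on $t$. In this set, the minimizers are pairwise disjoint minimizing boundaries, and $t$ is a Lipschitz function on their union.

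By \cite[Corollary 1.6]{CMSW} and Theorem \ref{thm:family}, for almost every $t$ all these minimizers satisfy both $\dim\sing\Sigma\le n-10-\epsilon_n$ and \eqref{eq:main}. Choosing such a $t$ proves Theorem \ref{thm:plateau}.

In the homological problem, the reduction in \cite[Section 9]{CMSW} ends with two more steps. It restores the multiplicities of the components, and it makes the minimizer unique by a conformal factor equal to $1$ on its support. Neither step changes the singular points of the components or their tangent cones. This proves Theorem \ref{thm:homology}.

Finally, a tangent cone with spine of dimension at least $n-8$ is the product of $\R^{n-8}$ with a minimizing hypercone in $\R^9$. Under the hypothesis of Corollary \ref{cor:class}, every singular point is therefore quadratic, and the corollary follows.\qed

\begin{thebibliography}{CMSW}
\bibitem[BG]{BG} E.~Bombieri and E.~Giusti, \emph{Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. 15 (1972).
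\bibitem[CN]{CN} J.~Cheeger and A.~Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. 66 (2013).
\bibitem[Ch]{Ch} Z.~Cheng, \emph{Generic metrics on $S^{n+1}$ preclude linearly stable singular tangent cones of area-minimizing boundaries}, arXiv:2604.08822.
\bibitem[CMS1]{CMS1} O.~Chodosh, C.~Mantoulidis and F.~Schulze, \emph{Generic regularity for minimizing hypersurfaces in dimensions 9 and 10}, arXiv:2302.02253.
\bibitem[CMS2]{CMS2} O.~Chodosh, C.~Mantoulidis and F.~Schulze, \emph{Improved generic regularity of codimension-1 minimizing integral currents}, arXiv:2306.13191.
\bibitem[CMSW]{CMSW} O.~Chodosh, C.~Mantoulidis, F.~Schulze and Z.~Wang, \emph{Generic regularity for minimizing hypersurfaces in dimension 11}, arXiv:2506.12852.
\bibitem[ES]{ES} N.~Edelen and G.~Sz\'ekelyhidi, \emph{A Liouville-type theorem for cylindrical cones}, arXiv:2301.05967.
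\bibitem[FRS]{FROS} A.~Figalli, X.~Ros-Oton and J.~Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020).
\bibitem[HS]{HS} R.~Hardt and L.~Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985).
\bibitem[Si87]{Si87} L.~Simon, \emph{A strict maximum principle for area minimizing hypersurfaces}, J. Differential Geom. 26 (1987).
\bibitem[Si94]{Si94} L.~Simon, \emph{Uniqueness of some cylindrical tangent cones}, Comm. Anal. Geom. 2 (1994).
\bibitem[Si21]{Si21} L.~Simon, \emph{A Liouville-type theorem for stable minimal hypersurfaces}, Ars Inven. Anal. (2021), Paper No.~5.
\bibitem[SS]{SS} L.~Simon and B.~Solomon, \emph{Minimal hypersurfaces asymptotic to quadratic cones in $\R^{n+1}$}, Invent. Math. 86 (1986).
\bibitem[Sm]{Sm} N.~Smale, \emph{Generic regularity of homologically area minimizing hypersurfaces in eight dimensional manifolds}, Comm. Anal. Geom. 1 (1993).
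\bibitem[Sz]{Sz} G.~Sz\'ekelyhidi, \emph{Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.
\bibitem[YC]{YC} Y.~Yomdin and G.~Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}

\end{document}
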